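\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{step}{Step}
\newtheorem{stepb}{Step}

\def\C{\mathbf{C}}
\def\D{\mathbf{D}}
\def\N{\mathbf{N}}
\def\Ex{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\len{\mathcal{H}^1}
\def\Crit{\mathcal{C}}
\def\ol{\overline}
\def\from{\colon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Mod}{Mod}

\title{Polynomial Fatou components with a removable boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the boundary of a bounded Fatou component of a cubic polynomial is conformally removable, unless the component is eventually a Siegel disk. In higher degree the same holds under a condition on the persistently recurrent critical points. We also extend Kahn's theorem on the removability of Julia sets to a class of polynomials of arbitrary degree in which parabolic cycles are allowed.
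\end{abstract}

\section{Introduction and basic properties}

A compact set $E\subset\C$ is (conformally) \emph{removable} if every homeomorphism of the sphere that is holomorphic outside $E$ is a M\"obius map. This article is about the removability of curves that arise in polynomial dynamics. The main result is

\begin{main}\label{t:cubic}
Let $f$ be a cubic polynomial and let $U$ be a bounded Fatou component that is not eventually mapped to a Siegel disk. Then $\partial U$ is removable.
\end{main}

The set $\partial U$ is a Jordan curve, by work of Roesch \cite{Ro} for cubic polynomials with a fixed point of multiplier $1$, and of Roesch and Yin \cite{RY} in general. Theorem~\ref{t:cubic} implies that this curve is determined, up to a M\"obius map, by its conformal welding. Nothing is assumed about the second critical point. It may lie on $\partial U$ and recur arbitrarily fast, and the Julia set may fail to be locally connected or have positive area.

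Most known results on removability in dynamics need a quantitative form of expansion. They come from the theorems of Jones \cite{Jo} and Jones--Smirnov \cite{JS} on John and H\"older domains, or from growth of the derivative along the critical orbits \cite{RS}. Lyubich, Merenkov, Mukherjee and Ntalampekos \cite{LMMN} allowed parabolic points, for geometrically finite polynomials with connected Julia set. Kahn \cite{Ka} allowed arbitrary recurrence, for finitely renormalizable quadratic polynomials with all cycles repelling. Under weaker expansion, Ha\"{\i}ssinsky \cite{Ha} obtained the conclusion for homeomorphisms that are conjugacies. To our knowledge, removability was not known for arbitrary recurrence beyond degree two, nor for recurrence combined with a parabolic point.

We obtain two statements in arbitrary degree. A critical point $c$ in the Julia set is \emph{persistently recurrent} if $c\in\omega(c)$ and if, for each $\eta>0$, the orbit segments $y,\dots,f^n(y)$ in $\omega(c)$ along which the disk $B(f^n(y),\eta)$ pulls back univalently have bounded length. We say that $c$ is \emph{of quadratic type} if it is simple and is the only critical point in $\omega(c)$.

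\begin{main}\label{t:boundary}
Let $f$ be a polynomial with connected Julia set, and let $U$ be a bounded Fatou component that is eventually mapped to an attracting or parabolic cycle of components. Suppose that every persistently recurrent critical point on the boundary of this cycle is of quadratic type. Then $\partial U$ is removable.
\end{main}

We call $f$ \emph{expansive on continua} if there is $\eta>0$ such that every non-degenerate continuum in the Julia set has an iterate of diameter greater than $\eta$. This condition takes the place of finite renormalizability (Remark~\ref{r:expansive}).

\begin{main}\label{t:julia}
Let $f$ be a polynomial without Siegel disks whose Julia set $J$ is connected and locally connected. Suppose that $f$ is expansive on continua and that every persistently recurrent critical point is of quadratic type. Then $J$ is removable.
\end{main}

Theorem~\ref{t:julia} contains the theorems of \cite{Ka} and \cite{LMMN} quoted above. We do not settle the case of persistently recurrent critical points that are not of quadratic type, for either $\partial U$ or $J$.

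The starting point is an idea of \cite{Ro}. A parabolic basin has no internal rays, but accesses with a prescribed itinerary can replace them, and they give a puzzle. We use periodic accesses for this purpose in section~\ref{s:graphs}. In section~\ref{s:access} we use all the itineraries of a full shift at once. The resulting curves cross $\partial U$ at finitely many points and are numerous enough to have positive modulus. Section~\ref{s:fences} turns this into a criterion for removability. Theorems~\ref{t:cubic} and~\ref{t:boundary} are proved in section~\ref{s:puzzles}, and Theorem~\ref{t:julia} in section~\ref{s:julia}. The overall plan is Kahn's: cross the set along Cantor sets of points, and treat a Cantor set around the critical orbit separately. His quasiconformal tilings are replaced by a covering argument in the manner of Heinonen and Koskela \cite{HK}.

\medskip
Standard facts of dynamics can be found in \cite{DH,Mi1}, and those on moduli of curve families in \cite{Va}. Throughout, $f$ has degree $d\ge2$, Julia set $J$ and filled-in Julia set $K$. Periodic points count as preperiodic. For a disk $B=B(x,r)$ we write $\lambda B=B(x,\lambda r)$. Length is denoted by $\len$ and the norm of $L^2(\C)$ by $\|\cdot\|$.

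If a disk $\Delta$ contains $f^n(x)$, its \emph{pull-back} to $x$ is the component of $f^{-n}(\Delta)$ containing $x$. It is simply connected, and its \emph{degree} is the degree of $f^n$ on it. A point $x\in J$ is \emph{conical} if there are $\eta>0$ and $D$ such that, for infinitely many $n$, the pull-back of $B(f^n(x),\eta)$ to $x$ has degree at most $D$. Preimages of conical points are conical. A point that is conical for $f$ is conical for every iterate of $f$.

We rely on three known results.

\begin{thm}[Roesch--Yin \cite{RY}]\label{t:RY}
Let $U$ be a bounded Fatou component that is not eventually a Siegel disk. Then $\partial U$ is a Jordan curve. Suppose moreover that $J$ is connected and $f(U)=U$. Then $K\setminus U$ is a disjoint union of continua $L_x$, $x\in\partial U$, called limbs, with $L_x\cap\ol U=\{x\}$. If $L_x\ne\{x\}$, then two external rays landing at $x$ separate $L_x\setminus\{x\}$ from $\ol U\setminus\{x\}$, and $L_{f^n(x)}$ contains a critical point for some $n\ge0$.
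\end{thm}

Let $\Gamma(F_1,F_2)$ be the family of curves in $\C$ joining two disjoint continua $F_1,F_2$. A set $N$ is \emph{NED} if, for all $F_1,F_2$, the modulus of $\Gamma(F_1,F_2)$ is unchanged when one keeps only the curves that avoid $N$, except possibly at their endpoints. For compact sets this property is conformally invariant and equivalent to having absolute area zero \cite{AB}. We call a set \emph{negligible} if it lies in a countable union of compact NED sets. Countable sets are negligible, and so are the preimages of negligible sets under $f$.

\begin{thm}[Ntalampekos \cite{Nt}]\label{t:NED}
A countable union of compact NED sets is NED.
\end{thm}

\begin{thm}[Branner--Hubbard, Yoccoz, Lyubich]\label{t:BH}
Let $V_1,\dots,V_s$ be Jordan disks with disjoint closures, compactly contained in a Jordan disk $V$. Let $g\from\bigcup V_i\to V$ be holomorphic and map each $V_i$ properly onto $V$, with degree two for $i=1$ and degree one otherwise. Suppose that the critical point lies in $K(g)=\bigcap_n g^{-n}(V)$ and that its component in $K(g)$ is not periodic. Then $K(g)$ is NED.
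\end{thm}

Indeed, the pull-backs of a collar of $\partial V$ form a nested system of annuli, and the sum of their moduli diverges around every point of $K(g)$; see \cite{BH}, \cite{Ly} and \cite[\S2]{Mi2}. This gives absolute area zero \cite[Theorem~2.16]{Mc}.

\section{Fences and removability.}\label{s:fences}

\begin{dfn}\label{d:fence}
Let $E\subset\C$ be compact. A \emph{fence} between two points $y\ne z$ is a random compact set $\beta\subset\C$ with the following properties:
\begin{enumerate}
\item[(a)] $\beta\cap E$ is finite;
\item[(b)] two disks centered at $y$ and $z$, not depending on $\beta$, lie in different components of $\C\setminus\beta$;
\item[(c)] there is a constant $C$ such that $\Ex\int_\beta\rho\,d\len\le C\|\rho\|$ for every Borel function $\rho\ge0$.
\end{enumerate}
The set $E$ is \emph{permeable} if there is a fence between every $y\in E$ and every $z\neq y$.
\end{dfn}

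If $z\notin E$, a small circle about $z$ whose radius is uniformly distributed in an interval is a fence. So only the case $z\in E$ needs to be checked.

\begin{prop}\label{p:criterion}
Let $E_0\subset J$ be compact with $f(E_0)\subset E_0$. Suppose that $E_0$ is permeable and that its non-conical points form a negligible set. Then $E=f^{-m}(E_0)$ is removable for every $m\ge0$.
\end{prop}

Let $h$ be a homeomorphism of the sphere that is holomorphic outside $E$, normalized by $h(\infty)=\infty$. We show in three steps that $h$ is affine.

\begin{step}\label{st:ball}
For each conical point $x\in E$ there are a constant $C(x)$ and arbitrarily small disks $B$ centered at $x$ such that
\begin{equation}\label{e:ball}
\bigl(\diam h(5B)\bigr)^2\le C(x)\,\area h(B\setminus E).
\end{equation}
\end{step}

\begin{proof}
There are a disk $\Delta=B(y,\eta)$ with $y\in E_0$, and an infinite sequence of times $n\ge m$, such that $f^n(x)\to y$ and the pull-back $W$ of $\Delta$ to $x$ has degree at most $D$. The constants below do not depend on $n$.

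Take a fence for $E_0$ between $y$ and each point of the circle $\partial(\frac12\Delta)$. By (b), finitely many of them separate a fixed disk $\Delta'\Subset\frac12\Delta$ centered at $y$ from this circle. Let $\beta$ be the intersection of their union with the closure of $\frac12\Delta$. It satisfies (a) and (c), and it separates $\Delta'$ from $\partial\Delta$.

Let $\Delta''=\theta\Delta'$, where $\theta>0$ is small. For large $n$ we have $f^n(x)\in\Delta''$. Let $W''\subset W'$ be the pull-backs of $\Delta''$ and $\Delta'$ to $x$, and define $B$ by $5B=B(x,\dist(x,\partial W'))$. The modulus of $W'\setminus\ol{W''}$ is at least $\frac1{2\pi D}\log\frac1\theta$. So if $\theta$ is small in terms of $D$, Koebe's theorem gives
\[
W''\subset B\subset 5B\subset W'\Subset W.
\]
The radius of $B$ tends to $0$, because $x\in J$ and $f^n$ is uniformly bounded on $W'$. Put
\[
L=\diam h(W'),\qquad \delta=\dist\bigl(h(W'),h(\partial W)\bigr)>0.
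\]
It is enough to prove that $L\le C\delta$ and $\delta^2\le C\area h(W''\setminus E)$.

For the first inequality we may assume $L>2\delta$. The compact set $\beta'=W\cap f^{-n}(\beta)$ separates $W'$ from $\partial W$. It meets $E$ in a finite set, since $f^n(E)\subset E_0$. Given $\rho\ge0$, let $\rho_1=(\rho\circ h)|h'|$ on $W\setminus E$ and $\rho_1=0$ elsewhere, and let
\[
\rho_2(w)=\sum_{f^n(z)=w}\frac{\rho_1(z)}{|(f^n)'(z)|}.
\]
The sum has at most $D$ non-zero terms, so $\|\rho_2\|\le\sqrt D\,\|\rho_1\|\le\sqrt D\,\|\rho\|$. By (c),
\begin{equation}\label{e:lift}
\Ex\int_{h(\beta')}\rho\,d\len=\Ex\int_\beta\rho_2\,d\len\le C\sqrt D\,\|\rho\|.
\end{equation}
Choose $a\in h(\ol{W'})$ and $b\in h(\partial W)$ with $|a-b|=\delta$. The set $h(\beta')$ contains a continuum that separates $h(W')$ from the complement of $h(W)$. This continuum meets $[a,b]$ and has diameter at least $L$. Hence it meets every circle about $a$ of radius between $\delta$ and $L/2$. Take $\rho(\zeta)=1/|\zeta-a|$ on the annulus between these radii and $\rho=0$ elsewhere. With $\ell=\log(L/2\delta)$, inequality \eqref{e:lift} gives $\ell\le C\sqrt{2\pi D\ell}$. So $\ell$ is bounded, and $L\le C\delta$.

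For the second inequality, fix a simply connected domain $T$ in the basin of infinity that avoids the critical orbits and contains an arc $\alpha$ from a point $u\in\Delta''$ to a point outside $\ol\Delta$. Fix a disk $\Delta_u\Subset T\cap\Delta''$ centered at $u$. Let $g$ be a branch of $f^{-n}$ on $T$ with $g(u)\in W''$. Then $g(T)$ avoids $E$, $g(\Delta_u)\subset W''$, and $g(\alpha)$ joins $W''$ to $\partial W$. Koebe's distortion theorem, applied to the univalent map $h\circ g$ on the fixed domain $T$, yields
\[
\delta^2\le\bigl(\diam hg(\alpha)\bigr)^2\le C\area hg(\Delta_u)\le C\area h(W''\setminus E).\qedhere
\]
\end{proof}

\begin{step}\label{st:curves}
Let $E_{\rm con}$ be the set of conical points of $E$. For all rectifiable curves $\sigma$ outside a family of modulus zero, $\len(h(\sigma\cap E_{\rm con}))=0$.
\end{step}

\begin{proof}
It suffices to treat, for each integer $j$, the set $E_j$ of conical points with $C(x)\le j$. Let $\varepsilon>0$. By the Vitali covering lemma there are disjoint disks $B_i$, centered in $E_j$, of radii $r_i\le\varepsilon$ and satisfying \eqref{e:ball}, such that the disks $5B_i$ cover $E_j$. Put
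\[
\rho_\varepsilon=\sum_i\frac{\diam h(5B_i)}{r_i}\,\mathbf 1_{6B_i}.
\]
Bojarski's lemma \cite{Bo} states that $\|\sum a_i\mathbf 1_{6B_i}\|\le C\|\sum a_i\mathbf 1_{B_i}\|$ whenever $a_i\ge0$. Therefore
\[
\|\rho_\varepsilon\|^2\le C\sum_i\bigl(\diam h(5B_i)\bigr)^2\le Cj\,\area h\bigl(\{0<\dist(\cdot,E)<\varepsilon\}\bigr),
\]
and the right side tends to $0$ with $\varepsilon$. By Fuglede's lemma there is a sequence $\varepsilon\to0$ along which $\int_\sigma\rho_\varepsilon\,ds\to0$ for all $\sigma$ outside a family of modulus zero.

A curve of diameter greater than $12\varepsilon$ that meets $5B_i$ has length at least $r_i$ in $6B_i$. So $h(\sigma\cap E_j)$ is covered by sets whose diameters add up to at most $\int_\sigma\rho_\varepsilon\,ds$. It therefore has zero length.
\end{proof}

\begin{step}
The map $h$ is affine.
\end{step}

\begin{proof}
Let $F_1,F_2$ be disjoint continua. The set $E\setminus E_{\rm con}$ is negligible, and $|h'|\mathbf 1_{\C\setminus E}$ is locally square integrable. By Theorem~\ref{t:NED} and Step~\ref{st:curves}, the modulus of $\Gamma(F_1,F_2)$ is unchanged if we keep only the rectifiable curves $\sigma$ with
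\[
\len(h(\sigma\cap E))=0\qquad\text{and}\qquad\int_{\sigma\setminus E}|h'|\,ds<\infty.
\]
For such a curve the continuum $h(\sigma)$ has finite length, so it contains a rectifiable arc from $h(F_1)$ to $h(F_2)$. If $\rho$ is admissible for $\Gamma(h(F_1),h(F_2))$, then
\[
1\le\int_{h(\sigma)}\rho\,d\len\le\int_\sigma(\rho\circ h)|h'|\mathbf 1_{\C\setminus E}\,ds.
\]
The last integrand has norm at most $\|\rho\|$. Hence $\Mod\Gamma(F_1,F_2)\le\Mod\Gamma(h(F_1),h(F_2))$ for all $F_1,F_2$. By the characterization of quasiconformal maps through rings \cite[\S36]{Va}, $h$ is $1$-quasiconformal, and so it is affine. This proves Proposition~\ref{p:criterion}.
\end{proof}

\section{Random accesses.}\label{s:access}

Let $\Omega$ be a simply connected domain of the sphere with boundary in $\C$. Suppose that its Riemann map $\psi\from\D\to\Omega$ extends continuously to $\ol\D$. If $\infty\in\Omega$, we take $\psi(0)=\infty$. For an angle $t$ and $s\in[0,1]$, define an \emph{access} and an \emph{equipotential} by
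\[
A(t,s)=\psi\bigl(\{re^{i(t+s(1-r))}:\tfrac12\le r\le1\}\bigr),\qquad
S(s)=\psi\bigl(\{|\zeta|=\tfrac12+\tfrac s4\}\bigr).
\]
The access $A(t,s)$ crosses $S(s)$ and lands at $\psi(e^{it})$. For the same $s$, accesses of different angles are disjoint in $\Omega$.

A random angle $t$ has \emph{finite energy} if $\Ex\log^+(1/|t-t'|)<\infty$, where $t'$ is an independent copy of $t$ and distances are measured on the circle. The next lemma is a form of Beurling's classical estimate for the lengths of radii.

\begin{lem}\label{l:energy}
Let $t$ have finite energy, and let $s$ be uniform in $[0,1]$ and independent of $t$. Then $A(t,s)\cup S(s)$ satisfies condition {\rm(c)}.
\end{lem}

\begin{proof}
By conformal invariance we may work in $\D$. The claim for $S(s)$ follows from the Cauchy--Schwarz inequality. Let $\nu$ be the law of $t$ and put $\tau=1-r$. For fixed $r$, the angle $t+s\tau$ has density $\nu([\varphi-\tau,\varphi])/\tau$ at $\varphi$. Hence
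\[
\Ex\int_{A(t,s)}\rho\,d\len\le2\int_{1/2}^1\int_0^{2\pi}\rho(re^{i\varphi})\,\frac{\nu([\varphi-\tau,\varphi])}{\tau}\,d\varphi\,dr.
\]
We have $\int\nu([\varphi-\tau,\varphi])^2d\varphi\le\tau\,\Pr(|t-t'|\le\tau)$. So the right side is at most
\[
C\|\rho\|\Bigl(\int_0^{1/2}\Pr(|t-t'|\le\tau)\,\frac{d\tau}\tau\Bigr)^{1/2},
\]
and the last integral is finite because $t$ has finite energy.
\end{proof}

Angles of finite energy come from itineraries. We give $\{0,1\}^\N$ the fair Bernoulli measure.

\begin{dfn}
A Borel family $(x_\omega)$ of points of $J$, indexed by $\omega\in\{0,1\}^\N$, is \emph{branching} if there are $\eta>0$ and $N$ with the following property. Whenever $\omega$ and $\omega'$ first differ at the $n$-th digit, $|f^j(x_\omega)-f^j(x_{\omega'})|\ge\eta$ for some $j\le Nn$.
\end{dfn}

\begin{lem}\label{l:angles}
Let $(x_\omega)$ be a branching family in $\partial\Omega$, and let $t_\omega$ be a Borel choice of angles with $\psi(e^{it_\omega})=x_\omega$. Then $t_\omega$ has finite energy in each of the following cases:
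\begin{enumerate}
\item $\Omega$ is a Fatou component, possibly the basin of infinity, and $\Omega$ and its forward images are simply connected with locally connected boundaries;
\item $\Omega$ is the exterior of the Jordan boundary $\gamma$ of a bounded fixed component, and the orbits of the points $x_\omega$ stay at a positive distance from the critical points.
\end{enumerate}
\end{lem}

\begin{proof}
In the first case $\Omega$ has finitely many forward images. Read in their Riemann maps, $f$ is given by finitely many Blaschke products, which are Lipschitz on the circle.

In the second case, near a non-critical point of $\gamma$, the map $f$ is a local homeomorphism that preserves $\gamma$ and each of its two sides. By Schwarz reflection, the circle map $\psi^{-1}\circ f\circ\psi$ is analytic near the corresponding angle. It is therefore uniformly Lipschitz on small arcs about the orbits in question.

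In both cases there is $\Lambda>1$ such that the distance between two of our angles is multiplied by at most $\Lambda$ at each step, as long as it is small. The Riemann maps are uniformly continuous. So if $\omega$ and $\omega'$ first differ at the $n$-th digit, then $|t_\omega-t_{\omega'}|\ge c\Lambda^{-Nn}$ for some fixed $c>0$. This event has probability $2^{-n}$, and the energy is finite.
\end{proof}

\begin{prop}\label{p:permeable}
The boundary $\gamma$ of a bounded fixed attracting or parabolic component $U$ is permeable.
\end{prop}

\begin{proof}
On the Jordan curve $\gamma$, the map $f$ is topologically conjugate to $z\mapsto z^\delta$ for some $\delta\ge2$. We first show that every arc $I\subset\gamma$ contains a branching family whose orbits stay away from the critical points. Inverse branches are taken for $f|_\gamma$, and arcs are measured in the coordinate of $z^\delta$.

Choose a periodic point $a\in\gamma$ that is on no critical orbit. Then no iterated preimage of $a$ is critical. Choose an inverse branch $g_*$ of some iterate that sends $a$ to the interior of $I$. Choose also a backward orbit of $a$ that leaves the cycle of $a$ and then converges to it. Together with the cycle, this backward orbit forms a compact set $H$ without critical points.

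Let $A$ be a small closed arc centered at $a$. Then $g_*(A)\subset I$, and the intermediate images of $A$ under $g_*$ avoid the critical points. For a suitable large $l$ there are two branches $g_0,g_1$ of $f^{-l}$ that map $A$ into itself: $g_0$ follows the cycle, and $g_1$ follows the chosen backward orbit. Their images are disjoint. All the intermediate images are short arcs that meet $H$, so they also avoid the critical points. The points
\[
x_\omega=g_*\Bigl(\bigcap_n g_{\omega_1}\circ\cdots\circ g_{\omega_n}(A)\Bigr)
\]
form the required family.

Now let $y\ne z$ be points of $\gamma$. Take a closed arc in each component of $\gamma\setminus\{y,z\}$, and in each of them a random point $x_1$, resp.\ $x_2$, from such a family. Let $s$ be uniform in $[0,1]$ and independent of these points. Let $\beta$ be the union of the four accesses with parameter $s$ that land at $x_1$ and $x_2$, from $U$ and from the exterior of $\gamma$, and of the two equipotentials $S(s)$.

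We have $\beta\cap\gamma=\{x_1,x_2\}$, which is (a). Condition (c) follows from Lemmas~\ref{l:energy} and~\ref{l:angles}. The set $\beta$ contains a Jordan curve that crosses $\gamma$ exactly at $x_1$ and $x_2$, so it separates $y$ from $z$. By continuity of the two Riemann maps, all the sets $\beta$ lie in one compact set that avoids $y$ and $z$. This gives (b).
\end{proof}

\section{Limbs and graphs.}\label{s:graphs}

In this section and the next, $J$ is connected unless stated otherwise.

\begin{dfn}
A \emph{graph} is a closed connected set $Z\subset\C$ that contains a neighbourhood of infinity, satisfies $f(Z)\subset Z$, and meets $J$ in a finite set whose cycles are repelling or parabolic. The \emph{pieces of depth $n$} are the components of $\C\setminus f^{-n}(Z)$, and $P_n(x)$ is the one containing $x$.
\end{dfn}

Pieces are bounded and simply connected, and any two are nested or disjoint. The map $f$ sends a piece of depth $n+1$ properly onto a piece of depth $n$. If $x\in J$ is not preperiodic, then $P_n(x)$ is defined for every $n$. Finite unions and preimages of graphs are graphs. One may also add to a graph all the external rays that land on the orbit of a preperiodic point whose cycle is repelling or parabolic.

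\begin{dfn}
Let $E\subset J$ be compact with $f(E)\subset E$, and let $\Crit$ be the set of critical points in $E$ that are not preperiodic. A graph is \emph{adapted} to $E$ if:
\begin{enumerate}
\item[(i)] $\bigcap_n\ol{P_n(x)}=\{x\}$ for every $x\in E$ that is not preperiodic;
\item[(ii)] for every critical point $c\notin\Crit$ and all large $n$, no piece of depth $n$ contains both $c$ and a point of $E$.
\end{enumerate}
\end{dfn}

We use the graphs of \cite{Ro,RY}. Let $U$ be a bounded attracting or parabolic component of period $k$. In the Riemann map of $U$, the iterate $f^k$ is a Blaschke product. Each of its repelling periodic points on the circle is the endpoint of an invariant arc in the disk. This gives a periodic access in $U$, landing at a periodic point of $\partial U$. By the snail lemma, all the cycles on $\partial U$ are repelling or parabolic, so periodic external rays land on them.

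Fix one such access, landing at $a$. Let $Z_U$ be the union of the following sets:
\begin{itemize}
\item the closed exterior of an equipotential of the basin of infinity;
\item the forward orbit of a closed attracting disk, or closed attracting petal, of $U$;
\item the closure of the forward orbit of the access;
\item the external rays that land on the cycle of $a$.
\end{itemize}
The forward orbit of the access enters the disk or petal, so $Z_U$ is a graph.

Let $U'$ be a component that is eventually mapped to $U$. Every compact subset of $U'$ lies in the interior of $f^{-n}(Z_U)$ for large $n$. The iterated preimages of $a$ are dense in $\partial U'$. Each of them is the endpoint of an access in $U'$ and of an external ray, both contained in $f^{-n}(Z_U)$ for large $n$. Joining two such accesses inside $U'$, we obtain:

\begin{itemize}
\item[$(*)$] Given two disjoint open arcs of $\partial U'$, the set $f^{-n}(Z_U)$ contains, for large $n$, a closed curve that meets $K$ only in $U'$ and at one point of each arc, and that separates the two arcs of $\partial U'$ between these points.
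\end{itemize}

\begin{prop}\label{p:adapted}
Let $\Gamma=\partial U\cup\dots\cup\partial f^{k-1}(U)$. There is a graph adapted to $\Gamma$.
\end{prop}

\begin{proof}
We start with $Z_U$. Let $U_i=f^i(U)$. We apply Theorem~\ref{t:RY} to $f^k$ and each $U_i$.

Let $x\in\partial U_i$ be a point that is not preperiodic, and put $X(x)=\bigcap_n\ol{P_n(x)}$. This is a continuum in $K\setminus U_i$. By $(*)$ it meets $\partial U_i$ only at $x$. Every other non-trivial limb is cut off by two rays landing at its root, so $X(x)\subset L_x$.

Only finitely many limbs contain a critical point of $f^k$, and the orbit of $x$ visits the root of each of them at most once. Hence the limb at $f^{kj}(x)$ is a point for large $j$. Since $f^{kj}(X(x))\subset X(f^{kj}(x))$, the continuum $X(x)$ is a point. This proves (i), which remains true when the graph is enlarged.

Now let $c\notin\Crit$ be a critical point of $f$, and fix $i$. If $c\in U_i$, then $c$ lies in no piece of large depth. Otherwise $c\in L_x$ for some $x\in\partial U_i$.

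If $x$ is preperiodic, we add to the graph the rays that land on its orbit. Then $c$ is on the graph or is separated by it from $\partial U_i$.

If $x$ is not preperiodic, then $c\ne x$ because $c\notin\Crit$. Suppose that $P_n(c)$ exists and meets $\partial U_i$ for every $n$. The continuum $\bigcap_n\ol{P_n(c)}\subset K$ then joins $c$ to $\partial U_i$, so it contains $x$. It follows that $P_n(c)=P_n(x)$ for all $n$, which contradicts (i).

After finitely many additions, (ii) holds.
\end{proof}

\section{Puzzles.}\label{s:puzzles}

Let $Z$ be a graph adapted to a set $E$. The \emph{degree} of a piece of depth $n$ is the degree of $f^n$ on it, and $\deg_n(x)$ is the degree of $P_n(x)$. Fix a depth $k_0$ with two properties: the pieces of depth $k_0$ that meet $E$ contain no critical point outside $\Crit$, and $\ol{P_{k_0}(c)}\cap Z=\emptyset$ for every $c\in\Crit$. The combinatorial arguments of the next two lemmas are standard in the theory of puzzles; compare \cite{KSS,KvS,RY}.

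\begin{lem}\label{l:conical}
If $x\in E$ is not preperiodic and $\liminf_n\deg_n(x)<\infty$, then $x$ is conical.
\end{lem}

\begin{proof}
A point of $J$ that is close to $Z$ is close to the finite set $Z\cap J$. An orbit in $J$ that stays close to this set forever follows a repelling or parabolic cycle, and so lands on it. Hence, for small $\varepsilon>0$, the orbit of $x$ is infinitely often at distance at least $\varepsilon$ from $Z$. We also take $\varepsilon<\dist(P_{k_0}(c),Z)$ for all $c\in\Crit$.

Suppose $\deg_n(x)\le D$. Let $m\ge n+k_0$ be the first time such that $\dist(f^m(x),Z)\ge\varepsilon$. We factor $f^m$ on $P_m(x)$ into single steps. The first $n$ steps have total degree at most $D$. For $n+k_0\le j\le m-k_0$, the point $f^j(x)$ lies in no $P_{k_0}(c)$, so $f$ is univalent on $P_{m-j}(f^j(x))$. At most $2k_0$ steps remain. Thus $\deg_m(x)\le Dd^{2k_0}$. As $B(f^m(x),\varepsilon)\subset P_0(f^m(x))$, the lemma follows.
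\end{proof}

\begin{lem}\label{l:persistent}
If $x\in E$ is not preperiodic and $\deg_n(x)\to\infty$, then $\omega(x)=\omega(c)$ for some persistently recurrent $c\in\Crit$. The set $\omega(c)$ is minimal and contains no preperiodic point.
\end{lem}

\begin{stepb}\label{sb:degree}
Among the pieces that meet the orbit of $x$, the degree tends to infinity with the depth.
\end{stepb}

\begin{proof}
Let $Q$ be such a piece, of depth $n$, and let $l$ be the first time at which $f^l(x)\in Q$. The pieces $P_{n+l-j}(f^j(x))$, $0\le j<l$, are pairwise disjoint, since otherwise the orbit would enter $Q$ earlier. Each critical point lies in at most one of them. So $\deg_{n+l}(x)$ is at most $2^{d-1}$ times the degree of $Q$.
\end{proof}

\begin{stepb}\label{sb:minimal}
The set $\omega(x)$ contains no preperiodic point. Each minimal subset $M\subset\omega(x)$ equals $\omega(c)$ for some persistently recurrent $c\in\Crit$.
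\end{stepb}

\begin{proof}
Let $N\ge k_0$. If $l$ consecutive points of the orbit of $x$ avoid $\bigcup_{c\in\Crit}P_N(c)$, then the piece of depth $l$ containing the first of them has degree at most $d^N$. By Step~\ref{sb:degree}, $l$ is bounded in terms of $N$. So the orbit of every $y\in\omega(x)$ meets $\bigcup_{c\in\Crit}\ol{P_N(c)}$, for every $N$. By (i), the closure of the orbit of $y$ contains a point of $\Crit$. In particular $y$ is not preperiodic, and $M$ contains some $c\in\Crit$. By minimality, $c\in M=\omega(c)$.

By (i) and compactness, the pieces $P_n(y)$ shrink uniformly for $y\in M$. They meet the orbit of $x$, so $\deg_n\to\infty$ uniformly on $M$. Given $\eta>0$, choose $l$ such that $\diam P_l(y)<\eta$ for all $y\in M$. If $y\in M$ and $B(f^n(y),\eta)$ pulls back univalently to $y$, then $\deg_{n+l}(y)\le d^l$. This bounds $n$, so $c$ is persistently recurrent.
\end{proof}

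\begin{stepb}
We have $\omega(x)=M$.
\end{stepb}

\begin{proof}
Let $O_N$ be the union of the pieces of depth $N$ that meet $M$. These sets shrink to $M$. For large $N$, all the critical points in $O_N$ belong to $M$. It suffices to show that the orbit of $x$ eventually stays in $O_N$.

Suppose it does not. Since the orbit accumulates on $M$, there are times $a<b$, with $b-a$ arbitrarily large, such that $f^j(x)\in O_N$ for $a\le j<b$ and $f^b(x)\notin O_N$. The piece $P_N(f^b(x))$ is disjoint from $M$, and $f(M)\subset M$. So its pull-backs along this segment are disjoint from $M$. They lie in $O_N$, and therefore contain no critical point. Hence $P_{N+b-a}(f^a(x))$ has degree at most $d^N$, contrary to Step~\ref{sb:degree}. This proves Lemma~\ref{l:persistent}.
\end{proof}

\begin{prop}\label{p:negligible}
Suppose that $E$ has an adapted graph and that every persistently recurrent critical point in $E$ is of quadratic type. Then the non-conical points of $E$ form a negligible set.
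\end{prop}

\begin{proof}
The preperiodic points are countable. By Lemmas~\ref{l:conical} and~\ref{l:persistent}, it remains to fix a critical point $c\in\Crit$ of quadratic type, with $M=\omega(c)\ni c$ minimal and free of preperiodic points, and to show that $\{x:\omega(x)=M\}$ is negligible.

The pieces shrink uniformly on $M$, so there is $l$ such that $P_l(y)\Subset P_0(y)$ for all $y\in M$. Pulling back, $P_{n+l}(y)\Subset P_n(y)$ for all $y\in M$ and all $n$. Choose $m$ so large that the pieces of depth $m$ that meet $M$ contain no critical point other than $c$, and that $V=P_m(c)$ is disjoint from $f^j(V)$ for $0<j<l$.

Each $y\in M\cap V$ has a first return time $r\ge l$ to $V$, and $P_{m+r}(y)\Subset V$. These return domains are disjoint or equal. They cover $M\cap V$, which is compact because $M$ avoids $\partial V$. So there are finitely many of them, $V_1\ni c,V_2,\dots,V_s$.

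Let $g\from\bigcup V_i\to V$ be the first return map. The intermediate images of each $V_i$ are disjoint from $V$. So $g$ has degree two on $V_1$ and degree one on the other domains. Replace $V$ by a slightly smaller smooth disk that still contains all the $\ol{V_i}$, and the $V_i$ by its preimages. This does not change $K(g)$, and the disks now satisfy the hypotheses of Theorem~\ref{t:BH}. We have $c\in M\cap V\subset K(g)$. The component of $c$ in $K(g)$ lies in every $P_n(c)$, so it is $\{c\}$, and it is not periodic. Hence $K(g)$ is NED.

If $\omega(x)=M$, the orbit of $x$ visits $V$ infinitely often. Its late visits are close to $M\cap V$, so they lie in $\bigcup V_i$. Thus $x\in\bigcup_nf^{-n}(K(g))$, and this set is negligible.
\end{proof}

We can now prove the two statements on Fatou components.

\begin{proof}[Proof of Theorem~\ref{t:boundary}]
Let $k$ be the period of the cycle on which $U$ lands. For large $m$, the component $f^{km}(U)$ is fixed by $f^k$. Let $\gamma$ be its boundary. By Proposition~\ref{p:permeable}, applied to $f^k$, the curve $\gamma$ is permeable. By Propositions~\ref{p:adapted} and~\ref{p:negligible}, all its points outside a negligible set are conical for $f$, and hence for $f^k$. By Proposition~\ref{p:criterion}, $f^{-km}(\gamma)$ is removable, and so is its subset $\partial U$.
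\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cubic}]
The attracting or parabolic cycle of components on which $U$ lands contains a critical point. So $J$ contains at most one critical point, and that point is simple. If $J$ is connected, Theorem~\ref{t:boundary} applies.

If $J$ is not connected, the second critical point escapes. The closure of the critical orbits then meets $J$ in at most a parabolic cycle. A non-preperiodic orbit in $J$ accumulates at some point outside this cycle, and a small disk about that point pulls back univalently. So all but countably many points of $J$ are conical. Propositions~\ref{p:criterion} and~\ref{p:permeable} do not require $J$ to be connected, and we conclude as before.
\end{proof}

\section{The whole Julia set.}\label{s:julia}

From now on $f$ satisfies the hypotheses of Theorem~\ref{t:julia}, and $\eta$ is its constant of expansivity. Since $J$ is locally connected, there are no Cremer points. Two distinct points $y,z\in J$ are joined by a regulated arc $[y,z]\subset K$, and one of the following holds \cite{DH}:
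\begin{enumerate}
\item[(A)] the arc meets the closure of some bounded Fatou component $U$ in a crosscut, with endpoints $a\ne b$;
\item[(B)] the arc lies in $J$, and at each of its interior points there land two external rays that separate $y$ from $z$.
\end{enumerate}
The construction in the next lemma is Kato's \cite{Kat}.

\begin{lem}\label{l:branching}
Every non-degenerate continuum $I\subset J$ contains a branching family.
\end{lem}

\begin{proof}
The continua in $J$ of diameter at least $\eta/3$ form a compact set for the Hausdorff topology. So there is $N$ such that each of them has an iterate of order at most $N$ with diameter greater than $\eta$.

For each finite word $w$ we construct a compact set $A_w\subset I$ and a time $n_w$ such that $f^{n_w}(A_w)$ is a continuum of diameter greater than $\eta$. For the empty word take $A_w=I$. Given $A_w$, the continuum $f^{n_w}(A_w)$ contains two continua $C_0,C_1$ of diameter at least $\eta/3$, at distance at least $\eta/3$ from each other. Put $A_{wi}=A_w\cap f^{-n_w}(C_i)$, and choose $n_{wi}\le n_w+N$ with the required property.

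Let $x_\omega$ be the lexicographically smallest point of $\bigcap_nA_{\omega_1\dots\omega_n}$. If $w$ is the longest common prefix of $\omega$ and $\omega'$, then $|f^{n_w}(x_\omega)-f^{n_w}(x_{\omega'})|\ge\eta/3$. As $n_w$ grows at most linearly with the length of $w$, the family is branching.
\end{proof}

\begin{lem}\label{l:Jpermeable}
The set $J$ is permeable.
\end{lem}

\begin{proof}
Let $y\ne z$ be points of $J$, and let $s$ be uniform in $[0,1]$.

In case (A), take a closed arc in each component of $\partial U\setminus\{a,b\}$, and in each of them a random point from a branching family. At each of the two points take the access from $U$, and the access from the basin of infinity with the smallest angle in $[0,2\pi)$. Let $\beta$ be the union of these four accesses and of the equipotentials $S(s)$ of the two domains. It separates $a$ from $b$. It avoids the subarcs of $[y,z]$ from $y$ and $z$ to $\partial U$, so it separates $y$ from $z$.

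In case (B), take a random point $x$ from a branching family in a closed arc interior to $[y,z]$. Fix external angles $\alpha$ of $y$ and $\alpha'$ of $z$. The point $x$ has an external angle in each of the two intervals bounded by $\alpha$ and $\alpha'$, and we take the first one in each interval. Let $\beta$ be the union of the two corresponding accesses and of the equipotential $S(s)$. It separates $y$ from $z$.

In both cases $\beta$ meets $J$ in at most two points, and it stays in a fixed compact set that avoids $y$ and $z$. Condition (c) follows from Lemmas~\ref{l:energy} and~\ref{l:angles}.
\end{proof}

\begin{lem}\label{l:Jadapted}
There is a graph adapted to $J$.
\end{lem}

\begin{proof}
We claim that any two distinct points $y,z\in J$ are separated by a curve contained in some graph. In case (A) this follows from $(*)$.

In case (B) it is enough to find a preperiodic point in the interior of $[y,z]$. We use a theorem of Kiwi \cite{Ki}. For a polynomial with connected Julia set and no irrationally indifferent cycle, the points that cannot be separated in $J$ from a given point by finitely many preperiodic points form a connected set, which is a finite union of impressions of external rays. Here the impressions are points, so this set is a point. Hence $[y,z]$ has a preperiodic interior point, and the claim follows.

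The same curve separates neighbourhoods of $y$ and $z$. By compactness, there is a graph $Z$ such that $\diam(\ol P\cap J)\le\eta$ for every piece $P$ of depth $0$. We add to $Z$ a graph $Z_U$ for each cycle of bounded Fatou components, and the rays landing on the orbits of the preperiodic critical points in $J$.

Every Fatou point now lies in the interior of some $f^{-n}(Z)$. Together with the added rays, this gives (ii). It also shows that, for non-preperiodic $x\in J$, the continuum $\bigcap_n\ol{P_n(x)}$ lies in $J$. All its iterates have diameter at most $\eta$, so it is a point. This is (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:julia}]
By Lemma~\ref{l:Jadapted} and Proposition~\ref{p:negligible}, the non-conical points of $J$ form a negligible set. By Lemma~\ref{l:Jpermeable}, $J$ is permeable. Apply Proposition~\ref{p:criterion} with $E_0=J$.
\end{proof}

\begin{rmk}\label{r:expansive}
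A polynomial is expansive on continua as soon as the pieces of some graph shrink to points along $J$. Indeed, a non-degenerate continuum in $J$ then has an iterate that meets the graph. A later iterate contains one of finitely many repelling or parabolic periodic points, and a non-degenerate continuum in $J$ through such a point grows to a definite size.

Pieces shrink for finitely renormalizable polynomials with connected Julia set and only repelling cycles, by Yoccoz's theorem in degree two and by \cite{KvS} in general. Such a Julia set is therefore removable, in any degree, provided that the persistently recurrent critical points (if there are any) are of quadratic type.

Geometrically finite polynomials with connected Julia set also satisfy the hypotheses of Theorem~\ref{t:julia}. Their Julia sets are locally connected \cite{TY} and contain no recurrent critical point. They are expansive on continua because every non-preperiodic point of $J$ is conical with a uniform radius.
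\end{rmk}

\end{document}
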